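\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\w}{\mathfrak w}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{First cohomology and arithmeticity for lattices in $\SU(2,1)$}
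\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\Gamma$ be a lattice in $\SU(2,1)$. We prove that if $H^1(\Gamma,E)\neq 0$ for infinitely many irreducible finite-dimensional representations $E$ of $\SU(2,1)$, then $\Gamma$ is arithmetic. For non-arithmetic lattices this reduces the exceptions in Raghunathan's vanishing theorem to a finite set. It also characterizes the Picard modular groups, up to commensurability, among all non-uniform lattices.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
Let $G=\SU(2,1)$, let $V=\C^3$ be its standard representation, and let $D$ be the complex hyperbolic plane. Let $\Gamma\subset G$ be a lattice and $E$ an irreducible finite-dimensional complex representation of $G$. Most of the cohomology $H^*(\Gamma,E)$ lies in the middle degree $2$, and classes of degree $1$ are exceptional. Raghunathan \cite{Ra} shows that for cocompact $\Gamma$ they can occur only when $E$ is $\Sym^kV$ or its dual.

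For these representations the answer depends on $\Gamma$. Kazhdan \cite{Ka} and Borel and Wallach \cite{BW} use theta series to construct classes of degree $1$ for arithmetic lattices of \emph{simplest type}, that is, those defined by a Hermitian form over a CM field. Yasaki \cite{Ya} constructs a spine for the Picard modular group $\SU(2,1;\Z[i])$ and uses it to tabulate the cohomology with coefficients in $\Sym^kV$ for $k\leq 20$. For congruence lattices defined by division algebras there are vanishing theorems \cite{Cl,Kl2}, which rest on the trace formula.

These arithmetic methods say nothing about non-arithmetic lattices, of which at least $22$ commensurability classes exist \cite{DPP}. The Eichler--Shimura isomorphism \cite{Kl1,KZ,MYZ} describes $H^1(\Gamma,\Sym^kV)$ by twisted symmetric differentials, but they lie exactly on the boundary of the range in which curvature forces vanishing.

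In this paper we prove that \emph{if $\Gamma$ is not arithmetic, then $H^1(\Gamma,E)=0$ for all but finitely many irreducible $E$} (Theorem~\ref{thm:main}). Consequently, \emph{a non-uniform lattice is commensurable with a Picard modular group if and only if some subgroup $\Gamma'$ of finite index has $H^1(\Gamma',\Sym^kV)\neq0$ for infinitely many $k$} (Corollary~\ref{cor:picard}). The closest earlier result is the theorem of Bader, Fisher, Miller and Stover \cite{BFMS} and of Baldi and Ullmo \cite{BU} that infinitely many maximal totally geodesic subvarieties force arithmeticity. Their theorem has an analogue for $\SO(n,1)$, and ours does not. There a single embedded totally geodesic hypersurface produces classes for all of Raghunathan's exceptional representations \cite{Mi}, whether or not the lattice is arithmetic. We do not treat $\SU(n,1)$ for $n\geq3$, and we obtain no effective bound on the exceptional weights.

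Sections~\ref{sec:preliminaries} and \ref{sec:period} set up the period map $f$ of a Galois conjugate of $\Gamma$. This is a ramified holomorphic map from $D$ to a second copy of $D$; such maps are studied in \cite{CW,KM,BU}. Section~\ref{sec:frames} proves an ergodicity statement for the branched geometry defined by $f$, by a variant of the arguments of Hopf and Mautner. In Section~\ref{sec:eichler} we represent cohomology classes by holomorphic tensors in this geometry. In Section~\ref{sec:descent} we show that over a complex geodesic these tensors are single-valued, up to an error exponentially small in $k$. Section~\ref{sec:periods} uses the Solovay--Kitaev construction \cite{Ki} to show that they have no small approximate periods. In Section~\ref{sec:fibers}, an argument modeled on one of Adams \cite{Ad} turns these two facts into the finiteness of the fibers of $f$, which contradicts strong rigidity. The consequences for cohomology are drawn in Section~\ref{sec:cohomology}.

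\section{Preliminaries}\label{sec:preliminaries}
Let $h$ be the Hermitian form on $V$ for which the standard basis $e_0,e_1,e_2$ is orthogonal with norms $-1,1,1$. Then $D\subset\PP(V)$ is the set of negative lines. Let $\omega$ be its K\"ahler form, let $o=[e_0]$, and let $K$ be the stabilizer of $o$. Let $H\cong\SU(1,1)$ be the stabilizer of $e_2$, and set $K_H=H\cap K$. For $g\in G$, the set $S_g=gH\cdot o$ is the complex geodesic orthogonal to $ge_2$.

Let $A_1\in\g$ exchange $e_0$ and $e_1$ and annihilate $e_2$. Set $a_t=\exp(tA_1)$, and let $A_2$ be a $K_H$-conjugate of $A_1$ orthogonal to it. Let $\w\subset\g$ be the space of elements that map $\langle e_0,e_1\rangle$ and $\langle e_2\rangle$ into each other. It is stable under $H$, it generates $\g$, and it is the sum of the eigenspaces of $\ad A_1$ for the eigenvalues $\pm1$.

From here to the end of Section~\ref{sec:fibers}, $\Gamma$ is a neat non-arithmetic lattice and $X=\Gamma\backslash D$. One can compactify $X$ to a normal projective surface by adding a point at each cusp, and to a smooth projective surface $\overline X$ by adding an elliptic curve at each cusp \cite{Mok}. At a cusp we use a basis of $V$ in which
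\[
D=\{[\tau:u:1]\mid y=\operatorname{Im}\tau-|u|^2>0\}.
\]
The stabilizer $\Gamma_\infty$ of the cusp is a lattice in the Heisenberg group of transformations
\begin{equation}\label{eq:heisenberg}
(\tau,u)\mapsto(\tau+2i\bar\lambda u+s+i|\lambda|^2,\ u+\lambda),\qquad\lambda\in\C,\ s\in\R.
\end{equation}
We may assume that its center is generated by $\tau\mapsto\tau+1$. Then $q=e^{2\pi i\tau}$ and $u$ are local coordinates on $\overline X$.

Non-arithmeticity is used through the following theorem. It is contained in \cite[Theorem~1.5]{BFMS} and \cite[Theorem~1.3.1]{BU}, which build on \cite{Si,EG}.

\begin{thm}\label{thm:conjugate}
There is an automorphism $\sigma$ of $\C$, non-trivial on the field generated by $\tr\Ad\Gamma$, such that $\gamma\mapsto\gamma^\sigma$ is conjugate to a representation $\rho:\Gamma\to G$ that underlies a polarized complex variation of Hodge structure on $X$.
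\end{thm}

Being a Galois conjugate of the inclusion, $\rho$ is injective, has Zariski dense image in $\SL_3(\C)$, and takes unipotent elements to unipotent elements. We write $D'$ for a second copy of $D$, on which $\Gamma$ acts through $\rho$.

\section{The period map}\label{sec:period}
\subsection{Rank}
\begin{prop}\label{prop:rank}
After composing $\sigma$ with complex conjugation if necessary, there is a $\Gamma$-equivariant holomorphic map $f:D\to D'$ of generic rank $2$.
\end{prop}
\begin{proof}
Since $\rho$ is not unitary, the Hodge decomposition has at least two summands. Conjugation reverses their order, so we may assume that the smallest step of the Hodge filtration is a line. It defines an equivariant holomorphic map $f:D\to\PP(V)$. If the Hodge numbers are $(1,1,1)$, then $f$ has rank at most $1$ by Griffiths transversality. If they are $(1,2)$, then $f$ takes values in $D'$. By Zariski density $f$ is not constant, so it remains to exclude rank $1$.

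Suppose $f$ has rank $1$. Near a general point its image is a germ of a smooth curve. Taking $r$-jets gives an equivariant meromorphic map from $D$ to the variety of $r$-jets of unparametrized curves in $\PP(V)$. The Zariski closure $\mathcal J_r$ of its image is irreducible and stable under $\SL_3(\C)$.

If some $\mathcal J_r$ has no dense orbit, then it has a non-constant invariant rational function, by Rosenlicht's theorem. This pulls back to a non-constant meromorphic function on $X$, which is rational because the cusps have codimension $2$. After Stein factorization we obtain a fibration of a Zariski open subset of $X$ by connected algebraic curves, and $f$ is constant on their lifts. The fundamental group of a fiber has normal image in $\Gamma$, and under $\rho$ this image fixes a point of $\PP(V)$. It is therefore central, and hence trivial. Thus an algebraic curve lifts to the bounded domain $D$, which is impossible.

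Hence every $\mathcal J_r$ has a dense orbit, and $\dim\mathcal J_{r+1}=\dim\mathcal J_r$ for some $r$. The map between these two dense orbits is \'etale. Since an $(r+1)$-jet determines the tangent line to the curve of $r$-jets, the dense orbit of $\mathcal J_{r+1}$ carries an invariant line field tangent to our curve of jets. Its integral curves are orbits of one-parameter subgroups. So the space of $Y\in\mathfrak{sl}_3(\C)$ whose vector field is tangent to the image of $f$ is non-zero. By analytic continuation this space does not depend on the germ, so it is invariant under $\rho(\Gamma)$. It is also proper, which contradicts Zariski density.
\end{proof}

Let $J$ be the Jacobian of $f$, a section of a line bundle on $X$, and fix a smooth metric on that bundle. Let $R$ denote the divisor of $J$, its support, and its inverse image in $D$.

\subsection{Cusps}
\begin{prop}\label{prop:cusp}
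At each cusp, $f$ maps a $\Gamma_\infty$-invariant neighborhood of the cusp biholomorphically onto a horoball in $D'$, and $f^*\omega$ is comparable to $\omega$ there. In particular, $R\subset X$ is compact.
\end{prop}
\begin{proof}
Choose coordinates on $D'$ in which $\rho(\Gamma_\infty)$ lies in the group \eqref{eq:heisenberg}, and write $f=(f_1,f_2)$. The generator of the center has a power in $[\Gamma_\infty,\Gamma_\infty]$, so it acts by $(f_1,f_2)\mapsto(f_1+a,f_2)$ with $a\neq0$. The function $\exp(2\pi if_1/|a|)$ of $(q,u)$ is bounded and has no zeros for $q\ne0$. Hence $a>0$, and $f_1-a\tau$ is holomorphic at $q=0$. Since $|f_2|^2<\operatorname{Im}f_1$, so is $f_2$.

On $q=0$ the derivative of $f_2$ is doubly periodic, so $f_2=bu+c$ there. Comparing commutators gives $a=|b|^2$. By a change of coordinates on $D'$ we arrange that $b=1$. Then $\rho|_{\Gamma_\infty}$ differs from the inclusion by a homomorphism to the center, which we remove by conjugating in the Heisenberg group. Now the entire function $(f_1-\tau)|_{q=0}$ increases by $2i\bar\lambda c$ under $u\mapsto u+\lambda$. It is therefore affine, which forces it to be constant and $c=0$. Thus
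\[
f(\tau,u)=(\tau+\text{const}+O(q),\ u+O(q)),
\]
and $f$ induces a biholomorphism between neighborhoods of the boundary curve.
\end{proof}

Fix such neighborhoods, so small that $R$ lies in the interior of their compact complement $X_0\subset X$.

\subsection{Monodromy}
A component of $R$ is \emph{contracted} if $f$ is constant on its lifts. A point $p\in R$ is \emph{ordinary} if $f$ has the form $(t,z_2)\mapsto(t^e,z_2)$ in suitable coordinates centered at $p$ and $f(p)$. We then write $\iota$ for any of the local deck transformations $t\mapsto\zeta t$, $\zeta^e=1$. On a component that is not contracted, all but finitely many points of $X$ are ordinary. The images of the non-ordinary points of $R$ therefore form a countable subset of $D'$, whose elements we call \emph{special values}.

\begin{lem}\label{lem:complete}
Let $c:[0,1)\to D$ be a path such that $f\circ c$ has finite length and its limit is not a special value. Then $c$ converges in $D$. In particular, a rectifiable path in $D'\setminus f(R)$ lifts from every point over its origin.
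\end{lem}
\begin{proof}
By Proposition~\ref{prop:cusp}, the image of $c$ in $X$ accumulates at a point $x$. If $x$ lies on a contracted curve, let $Z$ be its connected component in the union of these curves. Otherwise let $Z=\{x\}$. On a small neighborhood of $Z$, let $\delta$ be the distance between $f$ and its value on the adjacent lift of $Z$. This function vanishes only on $Z$ and is $1$-Lipschitz for $f^*\omega$. As the path has finite length, it eventually stays in the neighborhood, and $\delta\to0$ along it. If $Z$ were a curve, the limit of $f\circ c$ would be special. So $Z$ is a point and $c$ converges.
\end{proof}

A complex geodesic in $D'$ is \emph{generic} if it contains no special value and is transverse to every branch of $f(R)$. Almost every complex geodesic is generic.

\begin{defn}
Let $S$ be $D'$ or a generic complex geodesic. Two points of $D\setminus R$ are \emph{adjacent over $S$} if they are the ends of two lifts of one path in $S$, where the lifts avoid $R$ and begin at points $x_0$ and $\iota x_0$ that can be taken arbitrarily close to an ordinary point of $R\cap f^{-1}(S)$.
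\end{defn}

\begin{lem}\label{lem:chain}
Let $x$ and $x'$ lie in the same component of $f^{-1}(S)\setminus R$, with $f(x)=f(x')\notin f(R)$. Then they are joined by a finite chain of points adjacent over $S$.
\end{lem}
\begin{proof}
Join $x$ to $x'$ by a path whose image $c_0$ avoids $f(R)$. Choose a smooth homotopy $c_s$ of based loops in $S$ from $c_0$ to the constant loop, avoiding the special values and transverse to the countably many branches of $f(R)$. The fiber product of the square $[0,1]^2$ with $D$ over $D'$ is a surface, branched over the square at a discrete set. By Lemma~\ref{lem:complete} it is complete for the length metric pulled back from the square, so its closed balls are compact.

The lifts of the $c_s$ that start at $x$ stay in a bounded set. Hence only finitely many branch points are relevant, and after a small isotopy of the square the paths cross their images one at a time. The end of the lift is constant between crossings, and at a crossing it is unchanged or replaced by an adjacent point. It equals $x'$ for $s=0$ and $x$ for $s=1$.
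\end{proof}

\section{The space of frames}\label{sec:frames}
Define
\begin{align*}
\tM&=\{(x,g)\in(D\setminus R)\times G\mid g\cdot o=f(x)\},\\
\tM^{(2)}&=\{(x,x',g)\mid(x,g),(x',g)\in\tM\},
\end{align*}
and let $M$ and $M^{(2)}$ be their quotients by $\Gamma$. The space $M$ is connected, and we identify it with the diagonal component of $M^{(2)}$. The projections to $G$ are local diffeomorphisms. So both spaces inherit Haar measure and the left-invariant vector fields, and $K$ acts on them on the right. By Proposition~\ref{prop:cusp}, $M$ has finite volume.

Since $f(R)$ has real codimension $2$, Lemma~\ref{lem:complete} shows that the flow of each $Y\in\g$ is defined for all time almost everywhere. It preserves the measure, and we write it as $m\mapsto m\exp(tY)$. The integral manifolds of the Lie algebra of $H$ are called \emph{leaves}. Write $\nabla=(A_1,A_2)$ and $\Delta=A_1^2+A_2^2$.

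There are smooth compactly supported functions $0\le\chi_j\le1$ on $X\setminus R$ with
\begin{equation}\label{eq:cutoff}
\chi_j\to1\quad\text{and}\quad\int_M|\nabla\chi_j|^2\leq C\int_Xd\chi_j\wedge d^c\chi_j\wedge f^*\omega\to0.
\end{equation}
Indeed, the usual logarithmic cutoffs work along $R$ because $f^*\omega$ is a smooth form on $X$, and cutoffs with bounded gradient work at the cusps because the volume is finite.

\begin{prop}\label{prop:ergodic}
Let $\Omega\subset M^{(2)}$ be a measurable set, invariant under $K_H$ and $a_t$ up to null sets. Suppose that both projections $\Omega\to M$ are at most $d$-to-one. Then $\Omega$ is a union of connected components up to a null set. In particular, a measurable function on $M$ that is constant along almost every leaf is almost everywhere constant.
\end{prop}
\begin{proof}
Let $Y\in\w$ satisfy $[A_1,Y]=Y$, and let $s>0$ be small. Call $m\in M$ \emph{bad} if, for some $s'\in[0,s]$, the path that starts at $m$, follows $Y$ for time $s'$, and then follows $A_1$ cannot be continued forever.

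We claim that the bad set has measure $O(s)$. The points for which such a path stops on its first leg, or over a special value, form a null set. By Lemma~\ref{lem:complete}, any other bad point is obtained by flowing backward from a pair $(p,g')$, where $p\in R$ is ordinary and $g'\cdot o=f(p)$, in one of boundedly many ways. Modulo $\Gamma$ these pairs form a $6$-manifold of finite volume. The map
\[
(g',t,s')\mapsto g'a_{-t}\exp(-s'Y)
\]
has Jacobian $O(e^{-t})$, since $G$ is unimodular and $\Ad(a_{-t})Y=e^{-t}Y$. Integrating over $t\geq0$ and $s'\in[0,s]$ proves the claim.

If neither projection of $n\in M^{(2)}$ is bad, then
\[
n\exp(sY)a_t=na_t\exp(se^{-t}Y)\quad\text{for all $t\geq0$.}
\]
By the invariance of $\Omega$,
\[
\vol\{n\in\Omega\mid n\exp(sY)\notin\Omega\}\leq O(ds)+\vol\{n\in\Omega\mid n\exp(se^{-t}Y)\notin\Omega\}.
\]
As $\Omega$ has finite volume, the last term tends to $0$ when $t\to\infty$. Hence the distribution $\mu_Y=Y1_\Omega$ is a finite signed measure. Reversing time treats the eigenvalue $-1$, so this holds for all $Y\in\w$.

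Let $\nu=\sum|\mu_Y|$, the sum being over a basis of $\w$. Its measure class is $K_H$-invariant. For every $n$, the $a_t$-orbit of $n\kappa$ is complete for all but countably many $\kappa\in K_H$. To see this, note that by Lemma~\ref{lem:complete} the lift from $x$ of a ray in $S_g$ can stop only over a special value, or at one of the countably many points where $R$ meets the irreducible component of $f^{-1}(S_g)$ through $x$. By Fubini's theorem, the flow $a_t$ is complete $\nu$-almost everywhere. It therefore preserves the total variation of $\mu_Y$.

On the other hand, if $[A_1,Y]=\pm Y$, then $A_1\mu_Y=\pm\mu_Y$, so the flow multiplies $\mu_Y$ by $e^{\pm t}$. Thus $\mu_Y=0$ for all $Y\in\w$. Since $\w$ generates $\g$, the function $1_\Omega$ is locally constant almost everywhere.
\end{proof}

\section{Eichler integrals}\label{sec:eichler}
Let $P_k=\Sym^kV^*$ be the space of homogeneous polynomials of degree $k$ on $V$, with $\Gamma$ acting through $\rho$. Let $L=f^*\OO(-1)$, and let $Q\subset V^*$ be its annihilator. These are holomorphic bundles on $X$, and the form dual to $h$ is positive definite on $Q$. Constants denoted by $C$ do not depend on $k$.

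\subsection{Primitives}
We view a section of $L^{-k}$ over $D$ as a function of $x\in D$ and $v\in f(x)\setminus\{0\}$, homogeneous of degree $k$ in $v$. Every element of $P_k$ defines one.

At a cusp, $L$ is trivialized by $(f_1,f_2,1)$, and this extends it to a line bundle $\overline L$ on $\overline X$. The metric $-h$ on $L$ has semipositive curvature, positive off $R$, and its weight at the cusp is $-\log(y\circ f)$. Replacing the weight by its regularized maximum with a very negative constant gives a smooth semipositive metric on $\overline L$. Hence $\overline L$ is nef and big. A component $Z$ of $R$ has $L\cdot Z=0$ if it is contracted, and $L\cdot Z\geq1$ otherwise.

\begin{lem}\label{lem:primitive}
Let $k\geq1$, and let $(p_\gamma)$ be a $1$-cocycle with values in $P_k$. There is a holomorphic section $F$ of $L^{-k}$ over $D$ with $\gamma F-F=p_\gamma$ for all $\gamma\in\Gamma$.
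\end{lem}
\begin{proof}
The cocycle defines a torsor under $L^{-k}$ on $X$, and we need a section. At a cusp, its restriction to $\Gamma_\infty$ takes values in $\C[f_1,f_2]$. The difference operator in $f_1$ is surjective on this ring. After adding a coboundary, the restriction therefore vanishes on the center of $\Gamma_\infty$, and then it takes values in $\C[f_2]$. These functions are holomorphic at $q=0$, so the torsor extends to a torsor under $\overline L^{-k}$. Finally, $H^1(\overline X,\overline L^{-k})=0$ by the Kawamata--Viehweg theorem.
\end{proof}

Away from $R$, the section $F$ is locally a holomorphic function of $v\in V$. For $w\in V$, let $\partial_w$ be the directional derivative, and set
\[
\Phi_j(v,w)=\partial_w^jF(v),\qquad\Phi=\Phi_{k+1}.
\]
Then $\Phi_j$ is a meromorphic section of $L^{j-k}\otimes\Sym^jV^*$ over $D$, and its polar part is $\Gamma$-invariant. The section $\Phi$ is itself $\Gamma$-invariant, and by Euler's identity it lies in $L\otimes\Sym^{k+1}Q$. If $\Phi=0$, then $F\in P_k$ and the cocycle is a coboundary.

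\subsection{Poles}
Each derivative could add to the order of the pole along $R$. In fact only the last few do.

\begin{prop}\label{prop:poles}
There is an integer $C_0$, independent of $k$, such that $\Phi_j$ is holomorphic for $j\leq k-C_0$ and $J^{C_0}\Phi$ is holomorphic.
\end{prop}
\begin{proof}
Let $j\leq k+1$ be the least index for which $\Phi_j$ has a pole; if there is none, we are done. Let $\Pi$ be the polar divisor of $\Phi_j$ on $X$. Since $\Phi_{j-1}$ is holomorphic, $\Pi\leq R$. On the normalization of each component $Z$ of $\Pi$, the leading coefficient of $\Phi_j$ is a non-zero holomorphic section of
\[
L^{j-k}\otimes\Sym^jV^*\otimes\OO(\Pi).
\]

If $Z$ is contracted, its monodromy fixes a point of $D'$. Then $L$ and $V^*$ are unitary flat on $Z$, and so $\Pi\cdot Z\geq0$. If all components were contracted, we would have $\Pi^2\geq0$ and $\overline L\cdot\Pi=0$, contrary to the Hodge index theorem. So we may choose $Z$ not contracted.

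Let $v$ be a local generator of $L$, and let $\xi$ be a local holomorphic vector field on $X$. The contractions of $\Phi_j$ with $v$ and with $dv(\xi)$ are $(k-j+1)\Phi_{j-1}$ and $\xi\Phi_{j-1}$, which are holomorphic. Hence the leading coefficient lies in $L^{j-k}\otimes N^j\otimes\OO(\Pi)$, where $N\subset Q$ is the line subbundle on the normalization of $Z$ that annihilates $v$ and its derivative $v'$ along $Z$.

Let $n$ be a local generator of $N$. From $n(v)=n(v')=0$ we get $n'(v)=0$. Thus $n$ and $n'$ both lie in the positive definite space $Q$, and the Cauchy--Schwarz inequality shows that $\log h(n,n)$ is subharmonic. Hence $\deg N\leq0$, and
\[
0\leq(j-k)L\cdot Z+j\deg N+\Pi\cdot Z\leq(j-k)L\cdot Z+\Pi\cdot Z.
\]
There are finitely many possibilities for $\Pi$ and $Z$, so $k-j$ is bounded. Each of the remaining derivatives increases the polar divisor by at most $2R$.
\end{proof}

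\subsection{Normalization}
From here to the end of Section~\ref{sec:fibers}, assume that
\begin{equation}\label{eq:assumption}
H^1(\Gamma,P_k)\neq0\quad\text{for infinitely many $k$,}
\end{equation}
and let $k$ range over these values. A sequence is \emph{exponentially small} if it is $O(e^{-ck})$ for some $c>0$. For each $k$ choose a non-zero class, form $\Phi$, and define a function on $M$ by
\[
\varphi_k(x,g)=\Phi(ge_0,ge_2),
\]
where $\Phi$ is evaluated at $x$. Note that
\begin{equation}\label{eq:circle}
\varphi_k\bigl(m\diag(1,e^{-i\theta},e^{i\theta})\bigr)=e^{i(k+1)\theta}\varphi_k(m).
\end{equation}
The function $|J|^{C_0}|\varphi_k|$ descends to the bundle of lines $\PP(V/L)\to X$. There it is the norm of a non-zero holomorphic section of $\OO(k+1)$ twisted by a fixed line bundle. Scale the class so that its maximum over $X_0$ is $1$.

\begin{lem}\label{lem:bounded}
The functions $\varphi_k$ are uniformly bounded on compact subsets of $M$.
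\end{lem}
\begin{proof}
Only the cusps need attention. Identify one with a horoball $y\geq y_0$ in $D'$. For a dense set of $g$, the geodesic $S_g$ meets the horoball in a compact disc. On that disc, $|\varphi_k|$ is a fixed multiple of $y^{1/2}|\Phi((\tau,u,1),ge_2)|$. The maximum principle bounds $|\varphi_k|$ by $(y/y_0)^{1/2}$ times its maximum over the boundary of $X_0$.
\end{proof}

\begin{prop}\label{prop:lower}
The sequence $\varphi_k$ is not exponentially small on any non-empty open subset of $M$.
\end{prop}
\begin{proof}
Let $\psi_k=k^{-1}\log(|J|^{C_0}|\varphi_k|)$. Locally on $\PP(V/L)$, these functions become plurisubharmonic after adding one smooth function, and they are bounded above by $o(1)$. Their maximum over $X_0$ is $0$. By compactness and Hartogs' lemma \cite[\S3.2]{Ho}, a subsequence converges in $L^1_{\mathrm{loc}}$ to a quasi-plurisubharmonic function $\psi\leq0$ with maximum $0$.

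Along a leaf $ge_2$ is constant, so $|\varphi_k|$ is locally the modulus of a holomorphic function times a smooth factor independent of $k$. Hence $\Delta\psi\geq0$ on $M$, and $e^\psi$ is bounded by $1$ and subharmonic along almost every leaf. Caccioppoli's inequality gives
\[
\int_M\chi_j^2|\nabla e^\psi|^2\leq4\int_M|\nabla\chi_j|^2.
\]
By \eqref{eq:cutoff} and Proposition~\ref{prop:ergodic}, $\psi$ is constant. Thus $\psi=0$, which implies the statement.
\end{proof}

\section{Descent along leaves}\label{sec:descent}
\begin{defn}
Let $m=(x,g)$ and $m'=(x',g)$ be points of $\tM$. Write $m\sim m'$ if $x$ and $x'$ lie in the same component of $f^{-1}(S_g)\setminus R$. Write $m\approx m'$ if $\varphi_k(mb)-\varphi_k(m'b)$ is exponentially small, uniformly for $b$ in some neighborhood of $1\in G$.
\end{defn}

Both are $\Gamma$-invariant equivalence relations. We show that the first implies the second almost everywhere.

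\begin{lem}\label{lem:propagate}
Let $m_s$ and $m'_s$, $0\leq s\leq1$, be paths in $\tM$ over the same path in a coset $gH$. If $m_0\approx m'_0$, then $m_1\approx m'_1$.
\end{lem}
\begin{proof}
Let $w$ be a unit vector near $ge_2$. The two branches of $\Phi(\,\cdot\,,w)$ are holomorphic on a chain of discs in the geodesic orthogonal to $w$, and the number, size and overlaps of the discs may be taken independent of $w$. By Lemma~\ref{lem:bounded}, the difference of the branches is bounded on the chain independently of $k$. It is exponentially small on the first disc. By the three circles theorem it is exponentially small on a fixed part of the last one, uniformly in $w$.
\end{proof}

\begin{lem}\label{lem:local}
Let $p\in R$ be ordinary, let $g_0\cdot o=f(p)$, and suppose that $S_{g_0}$ is transverse to the branch of $f(R)$ defined by $p$. Then $(x,g)\approx(\iota x,g)$ for all $(x,g)\in\tM$ sufficiently close to $(p,g_0)$.
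\end{lem}
\begin{proof}
Realize $D'$ as the unit ball in $\C^2$ with $f(p)=0$. Take $v$ with first coordinate $1$, and represent $w$ modulo $v$ by a vector in $\C^2$. Choose local coordinates $(z_1,z_2)$ on $D'$, agreeing to first order with orthonormal linear coordinates, in which $f(t,z_2)=(t^e,z_2)$. Write $w=w_1\partial_{z_1}+w_2\partial_{z_2}$. Transversality says that $w_2\neq0$ for $w=g_0e_2$.

By Proposition~\ref{prop:poles}, $\partial_{z_1}^jF$ is holomorphic for $j\leq k-C_0$. So the expansion of $F$ contains no fractional power of $z_1$ with exponent below $k-C_0$, and $F\circ\iota-F$ is divisible by $z_1^{k-C_0}$. In the coordinates $(z,w)$, the operator $\partial_w$ is the vector field
\[
w_1\partial_{z_1}+w_2\partial_{z_2}+q_1\partial_{w_1}+q_2\partial_{w_2},
\]
where the $q_i$ are holomorphic in $z$ and quadratic in $w$. Give $z_1$ weight $2$, $w_1$ weight $1$, and $z_2,w_2$ weight $0$. Then $\partial_w$ lowers weights by at most $1$. Hence every term in the expansion of $\Psi=\Phi\circ\iota-\Phi$ has weight at least $k-2C_0-1$.

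Fix $t\neq0$, $z_2$ and $w$, with $(t,z_2)$ small. The function
\[
\zeta\mapsto\Psi(\zeta^2t,z_2,\zeta^ew_1,w_2)
\]
is holomorphic for $|\zeta|^e\leq2$, and it vanishes to order at least $e(k-2C_0-1)$ at $0$. By our normalization, its modulus on the boundary circle is at most
\[
C|t|^{-C}\bigl((1+\varepsilon)(4|w_1|^2+|w_2|^2)\bigr)^{(k+1)/2},
\]
where $\varepsilon\to0$ as $(t,z_2)\to0$. The Schwarz lemma at $\zeta=1$ gives
\[
|\Psi(t,z_2,w_1,w_2)|\leq C|t|^{-C}\bigl((1+\varepsilon)(|w_1|^2+|w_2|^2/4)\bigr)^{(k+1)/2}.
\]
For $(x,g)$ near $(p,g_0)$ and $w=ge_2$, the sum $|w_1|^2+|w_2|^2$ is close to $1$ and $w_2$ is bounded away from $0$. The right side is then exponentially small, locally uniformly off $t=0$.
\end{proof}

\begin{prop}\label{prop:descent}
Suppose that $S_g$ is generic and $g\cdot o\notin f(R)$. If $(x,g)\sim(x',g)$, then $(x,g)\approx(x',g)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:chain}, we may assume that $x$ and $x'$ are adjacent over $S_g$. Lift the path that defines the adjacency to a path in $gH$ ending at $g$, and apply Lemmas~\ref{lem:local} and \ref{lem:propagate}.
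\end{proof}

\section{Approximate periods}\label{sec:periods}
Fix a left-invariant Riemannian metric on $G$, and let $|\alpha|$ be the distance from $\alpha$ to $1$. Near a point $m=(x,g)\in\tM$, we regard $\varphi_k$ as a function on a neighborhood of $g$ in $G$.

\begin{defn}
Let $B$ be a small neighborhood of $g$. An element $\alpha\in G$ close to $1$ is a \emph{$B$-period} at $m$ if $\varphi_k(\alpha b)-\varphi_k(b)$ is exponentially small, uniformly for $b\in B$.
\end{defn}

\begin{prop}\label{prop:periods}
For every $m$ and $B$, the identity is isolated among the $B$-periods at $m$.
\end{prop}
\begin{proof}
Let $\s(m)$ be the set of $Y\in\g$ such that, for some $B$ and all small $t$, the element $\exp(tY)$ is a limit of $B$-periods. A product of $B$-periods and their inverses, all of whose partial products stay close to $1$, is a $B'$-period for a fixed smaller neighborhood $B'$. The product formulas for sums and brackets then show that $\s(m)$ is a Lie subalgebra. If non-trivial $B$-periods tend to $1$, then a subsequence of their powers approximates a one-parameter subgroup, so $\s(m)\neq0$. Suppose that this happens for some $m$.

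We first show that $\s(m)=\g$ for some $m$. Clearly $\s(m)\subset\s(m')$ for $m'$ near $m$. So $\s$ is locally constant on the open set where its dimension is greatest. The proof of Lemma~\ref{lem:propagate} applies to $\Phi(\alpha v,\alpha w)-\Phi(v,w)$, with neighborhoods independent of the small element $\alpha$, and gives $\s(ma_t)=\s(m)$. The map $(x,g)\mapsto\Ad(g^{-1})\s(x,g)$ thus descends to a continuous map from an invariant open subset of $M$ to a Grassmannian, and it carries the flow $a_t$ to $\Ad(a_{-t})$.

Almost every point of $M$ is recurrent. Since $\ad A_1$ is diagonalizable over $\R$, the only recurrent points of the Grassmannian are fixed. Hence one non-zero subalgebra $\s(m)$ is normalized by $\Ad(g)A_1$ for all $g$ in an open set. These elements span $\g$, so $\s(m)=\g$.

For this $m$ and some $B$, the $B$-periods are dense near $1$. We now use the Solovay--Kitaev construction to make the density quantitative. Since $\g$ has a basis of eight brackets, there are constants $C_1,C_2\geq1$ with the following property for small $\varepsilon$. If $\Sigma$ is $\varepsilon^2$-dense in the ball $|\alpha|\leq C_1\varepsilon$, then every element of this ball lies within $C_2\varepsilon^3$ of a word of length $33$ in $\Sigma^{\pm1}$. Indeed, first approximate it by an element of $\Sigma$. Up to $O(\varepsilon^3)$, the remainder is a product of eight commutators of elements of the ball, and replacing their entries by elements of $\Sigma$ causes a further error $O(\varepsilon^3)$.

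Choose $\varepsilon_0$ small and set $\varepsilon_{n+1}^2=C_2\varepsilon_n^3$. Starting from a finite set $\Sigma_0$ of $B$-periods, we obtain sets $\Sigma_n$ of elements of size $O(\varepsilon_n)$ that are $\varepsilon_n^2$-dense in the ball of radius $C_1\varepsilon_n$, where $\Sigma_{n+1}$ consists of words of length $33$ in $\Sigma_n^{\pm1}$. Every $\alpha$ with $|\alpha|\leq C_1\varepsilon_0$ is within $\varepsilon_n^2$ of a product $\alpha_0\cdots\alpha_n$ with $\alpha_i\in\Sigma_i$. Written in terms of $\Sigma_0$, this product has length at most $33^{n+1}$, and its partial products have size $O(\sum\varepsilon_i)=O(\varepsilon_0)$.

By Cauchy's estimates, $\varphi_k$ has Lipschitz constant at most $C^k$ near $m$. So there is $c>0$ such that
\[
|\varphi_k(\alpha b)-\varphi_k(b)|\leq C\,33^{n+1}e^{-ck}+C^k\varepsilon_n^2
\]
for all $n$, all $|\alpha|\leq C_1\varepsilon_0$, and all $b$ near $g$. As $\varepsilon_n$ decays doubly exponentially, the right side is exponentially small when $n$ is a large multiple of $\log k$. Take $\alpha=b\diag(1,e^{-i\theta},e^{i\theta})b^{-1}$ with $\theta=\pi/(k+1)$. By \eqref{eq:circle}, the left side is $2|\varphi_k(b)|$. This contradicts Proposition~\ref{prop:lower}.
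\end{proof}

\section{Fibers of the period map}\label{sec:fibers}
Discard the null set of points $(x,g)$ that do not satisfy the hypotheses of Proposition~\ref{prop:descent}. Then $\sim$ induces a countable equivalence relation $\RR$ on $M$. It preserves the measure, because related points have the same image in $G$. Since $\rho$ is injective, each class in $\tM$ maps bijectively onto a class in $M$.

\begin{lem}\label{lem:hyperfinite}
The relation $\RR$ is an increasing union of measurable equivalence relations $\RR_j$ with finite classes.
\end{lem}
\begin{proof}
Exhaust $M$ by compact sets $M_j$ such that $mb$ is defined for $m\in M_j$ and $|b|\leq2/j$. Let $\RR_j$ be generated by the pairs $(m,m')\in\RR\cap(M_j\times M_j)$ for which
\[
|\varphi_k(mb)-\varphi_k(m'b)|\leq e^{-k/j}\quad\text{whenever $k\geq j$ and $|b|\leq1/j$.}
\]
By Proposition~\ref{prop:descent}, these relations increase to $\RR$.

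An infinite class of $\RR_j$ would contain distinct points $mb_n$ with $m\in M_j$ and $b_n\to1$. Any two of them are joined by a finite chain of generating pairs. Hence $\varphi_k(mb_nb)-\varphi_k(mb_{n+1}b)$ is exponentially small for $|b|\leq1/j$. Lift $m$ to $(x,g)$. The elements $gb_nb_{n+1}^{-1}g^{-1}$ are then non-trivial $B$-periods for one neighborhood $B$, and they tend to $1$. This contradicts Proposition~\ref{prop:periods}.
\end{proof}

The next step uses the geometry of the source $D$.

\begin{prop}\label{prop:finite}
Almost every class of $\RR$ is finite.
\end{prop}
\begin{proof}
Let $I\subset\tM$ be the set of points with infinite class, and suppose that it is not null. The flows of $K_H$ and $a_t$ carry classes to classes, so they preserve $I$. Consider the measurable $\Gamma$-equivariant maps $\nu$ from $I$ to the probability measures on $\partial D$ that are constant on classes. Such maps exist: average the visual measures of the points $x'$ over the $\RR_j$-class of $(x,g)$, and take a weak-$*$ limit as $j\to\infty$.

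For any such map, $\nu(m)$ is almost everywhere supported on at most two points. Otherwise $\nu(m)^{\otimes3}$ charges the set of distinct triples. Pushing it forward by an equivariant center map gives a non-zero finite measure $\mu$ on $D$, depending only on the class. The function $x'\mapsto\int e^{-d(x',z)}\,d\mu(z)$ is positive and tends to $0$ at infinity. The class is a closed discrete subset of $D$, so the maximum over the class is attained on a finite non-empty subset. But in a measure-preserving relation on a space of finite measure, one can select finite non-empty subsets of infinite classes only on a null set.

Our family of maps is closed under countable convex combinations. So there is a member whose support $\Xi(m)$ almost everywhere contains the support of each other member. The family is also stable under composition with the flows of $K_H$ and $a_t$. Hence $\Xi$ is constant along almost every leaf of $I$.

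Let $\beta_\xi$ be a Busemann function of $\xi\in\partial D$, viewed as a function of $(x,g)$. It is strictly plurisubharmonic on $D$, and leaves project to complex curves in $D$, so $\Delta\beta_\xi>0$. Set $W=\sum_{\xi\in\Xi}\nabla\beta_\xi$ on $I$ and $W=0$ elsewhere. This field descends to $M$. As $d\beta_\xi$ has constant length for $\omega$,
\[
\int_M|W|^2\leq C\int_X\omega\wedge f^*\omega<\infty.
\]
Integration by parts along the leaves gives
\[
\int_{\Gamma\backslash I}\chi_j\sum_{\xi\in\Xi}\Delta\beta_\xi=-\int_M\nabla\chi_j\cdot W.
\]
The right side tends to $0$ by \eqref{eq:cutoff}, while the left side has positive lower limit by Fatou's lemma. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:lattice}
Under assumption \eqref{eq:assumption}, $\rho(\Gamma)$ is a lattice in $G$.
\end{prop}
\begin{proof}
By Propositions~\ref{prop:finite} and \ref{prop:ergodic}, almost every class of $\RR$ has the same finite cardinality $d$. Apply Proposition~\ref{prop:ergodic} again, this time to the graph of $\sim$ in $M^{(2)}$. Since $K$ is connected, we obtain a union $\mathcal U$ of components of
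\[
\{(x,x')\in(D\setminus R)^2\mid f(x)=f(x')\}
\]
such that, for almost every $g$, we have $(x,g)\sim(x',g)$ exactly when $(x,x')\in\mathcal U$. Thus $\mathcal U$ is an equivalence relation with classes of size $d$ on almost every fiber of $f$.

Let $p\in R$ be ordinary. If $S_g$ crosses the corresponding branch of $f(R)$ transversely near $f(p)$, its local inverse image in $D\setminus R$ is a punctured disc. So $(x,g)\sim(\iota x,g)$ on a non-empty open set, and $\mathcal U$ contains the component of the pairs $(x,\iota x)$. It therefore contains all pairs adjacent over $D'$. By Lemma~\ref{lem:chain} with $S=D'$, almost every fiber of $f$ is a single class. The fibers outside $f(R)$ are non-empty by Lemma~\ref{lem:complete}, so almost every fiber has exactly $d$ points.

Let $U\subset D\setminus R$ be a non-empty open set whose $\Gamma$-translates are disjoint. Almost every point of $D'$ lies in at most $d$ of the open sets $\rho(\gamma)f(U)$. Hence $\rho(\Gamma)$ is discrete. Its covolume is at most the volume of $X$ for $f^*\omega$, which is finite.
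\end{proof}

\section{Cohomology}\label{sec:cohomology}
We now drop the standing assumptions on $\Gamma$.

\begin{thm}\label{thm:main}
Let $\Gamma\subset\SU(2,1)$ be a non-arithmetic lattice. Then $H^1(\Gamma,E)=0$ for all but finitely many irreducible finite-dimensional representations $E$ of $\SU(2,1)$.
\end{thm}
\begin{proof}
Restriction to a subgroup of finite index is injective on $H^1$, so we may assume that $\Gamma$ is neat.

Suppose first that $E$ is not a symmetric power of $V$ or $V^*$. Raghunathan \cite{Ra} proves that the algebraic term in the Bochner formula for $E$-valued $1$-forms is then positive definite. Since $X$ is complete, every closed square-integrable form is exact. It remains to see that every class has a square-integrable representative.

By the theorems of van Est and Kostant, $H^1(\Gamma_\infty,E)$ is spanned by the two Heisenberg-invariant forms determined by $du\otimes e$ and $d\bar u\otimes e'$. Here the weights of $e$ and $e'$ are the two simple reflections of the highest weight $(a,b)$. The split torus acts on these vectors with weights $a$ and $b$, in some order. These are non-negative, so both forms have squared norm $O(y)$. As the volume element in the cusp is $y^{-3}dy$, the forms are square-integrable. Thus $H^1(\Gamma,E)=0$.

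The modules $\Sym^kV$, $\Sym^kV^*$ and $P_k$ differ by automorphisms of $\C$, so their cohomology groups have equal dimensions. If the theorem fails, then \eqref{eq:assumption} holds, and $\rho(\Gamma)$ is a lattice by Proposition~\ref{prop:lattice}. By strong rigidity \cite{Mo,Pr}, $\rho$ is induced by an automorphism of the adjoint group. Hence
\[
\sigma(\tr\Ad\gamma)=\tr\Ad\rho(\gamma)=\tr\Ad\gamma\quad\text{for all $\gamma\in\Gamma$,}
\]
contrary to Theorem~\ref{thm:conjugate}.
\end{proof}

\begin{cor}
Let $\Gamma$ be a torsion-free cocompact non-arithmetic lattice. For all but finitely many irreducible $E$,
\[
\dim H^i(\Gamma,E)=\begin{cases}\chi(\Gamma)\dim E&i=2,\\0&i\neq2.\end{cases}
\]
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to $E$ and $E^*$, and use Poincar\'e duality.
\end{proof}

For the converse we use the construction of \cite{Ka} and \cite[Chapter~VIII]{BW}. The only point to add is that one level serves for infinitely many weights.

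\begin{prop}\label{prop:theta}
An arithmetic lattice of simplest type has a subgroup $\Gamma'$ of finite index with $H^1(\Gamma',\Sym^kV)\neq0$ for infinitely many $k$.
\end{prop}
\begin{proof}
The Hermitian space defining the lattice underlies a rational symplectic space. Choose a unimodular lattice $\Lambda$ in it. The point $o\in D$ makes $(\Lambda\otimes\R)/\Lambda$ a principally polarized abelian variety, whose tangent space has a summand $o^\perp\cong\C^2$. Choose a theta function $\vartheta$ with characteristic such that $\vartheta(0)\neq0$, normalized so that $|\vartheta(z)|e^{-\pi|z|^2/2}$ is $\Lambda$-periodic. In the Fock model of the Weil representation, $\vartheta$ is a distribution vector fixed by a neat subgroup $\Gamma'$ of finite index. A linear flow on a torus returns close to the origin at arbitrarily large times. Hence $\vartheta|_{o^\perp}$ is not a polynomial, and its homogeneous part of degree $k+1$ is non-zero for infinitely many $k\geq1$.

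The polynomials of degree $k+1$ on $o^\perp$ are fixed by the special unitary groups at the other real places. By \cite[VIII.2]{BW}, they form the lowest $K$-type of a unitary representation of $G$ that has $(\g,K)$-cohomology in degree $1$ with coefficients in $\Sym^kV$ or its dual, and this $K$-type carries the cocycle. Pairing with $\vartheta$ gives a non-zero closed $1$-form $\eta$ on $\Gamma'\backslash D$. After complex conjugation if necessary, $\eta$ has type $(1,0)$ and takes values in $\Sym^kQ\subset\Sym^kV^*$, where $L$ and $Q$ are now defined by the identity map of $D$.

Suppose that $\eta=ds$. Then $s$ is an equivariant holomorphic map from $D$ to $\Sym^kV^*$. Restricting the polynomial $s_x$ to the line $x$ gives a holomorphic modular form of negative weight, which vanishes (by Koecher's principle if there are cusps). Since $ds_x$ vanishes to order $k$ along the line $x$, repeated differentiation shows that $s_x$ vanishes there to order $k+1$. So $s=0$, a contradiction.
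\end{proof}

The non-uniform arithmetic lattices in $G$ are, up to conjugacy, exactly those commensurable with Picard modular groups, and they are of simplest type. Theorem~\ref{thm:main} and Proposition~\ref{prop:theta} therefore give the following.

\begin{cor}\label{cor:picard}
A non-uniform lattice in $\SU(2,1)$ is commensurable with a conjugate of a Picard modular group if and only if it has a subgroup $\Gamma'$ of finite index such that $H^1(\Gamma',\Sym^kV)\neq0$ for infinitely many $k$.
\end{cor}

\begin{thebibliography}{99}
\bibitem{Ad} S.~Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology \textbf{33} (1994).
\bibitem{BFMS} U.~Bader, D.~Fisher, N.~Miller, and M.~Stover, \emph{Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds}, Invent. Math. \textbf{233} (2023); arXiv:2006.03008.
\bibitem{BU} G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. (2) \textbf{197} (2023); arXiv:2005.03524.
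\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.
\bibitem{Cl} L.~Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993).
\bibitem{CW} P.~B. Cohen and J.~Wolfart, \emph{Fonctions hyperg\'eom\'etriques en plusieurs variables et espaces des modules de vari\'et\'es ab\'eliennes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993).
\bibitem{DPP} M.~Deraux, J.~R. Parker, and J.~Paupert, \emph{New nonarithmetic complex hyperbolic lattices II}, Michigan Math. J. \textbf{70} (2021).
\bibitem{EG} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. (N.S.) \textbf{24} (2018).
\bibitem{Ho} L.~H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.
\bibitem{KM} A.~Kappes and M.~M\"oller, \emph{Lyapunov spectrum of ball quotients with applications to commensurability questions}, Duke Math. J. \textbf{165} (2016).
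\bibitem{Ka} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977).
\bibitem{KZ} I.~Kim and G.~Zhang, \emph{Eichler--Shimura isomorphism for complex hyperbolic lattices}, arXiv:1303.0074.
\bibitem{Ki} A.~Yu. Kitaev, \emph{Quantum computations: algorithms and error correction}, Russian Math. Surveys \textbf{52} (1997).
\bibitem{Kl1} B.~Klingler, \emph{Local rigidity for complex hyperbolic lattices and Hodge theory}, Invent. Math. \textbf{184} (2011).
\bibitem{Kl2} B.~Klingler, \emph{Symmetric differentials, K\"ahler groups and ball quotients}, Invent. Math. \textbf{192} (2013).
\bibitem{Mi} J.~J. Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology \textbf{24} (1985).
\bibitem{Mok} N.~Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, Perspectives in analysis, geometry, and topology, Progr. Math., vol.~296, Birkh\"auser, 2012.
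\bibitem{Mo} G.~D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Princeton Univ. Press, 1973.
\bibitem{MYZ} S.~M\"uller-Stach, X.~Ye, and K.~Zuo, \emph{Mixed Hodge complexes and $L^2$-cohomology for local systems on ball quotients}, arXiv:0707.3084.
\bibitem{Pr} G.~Prasad, \emph{Strong rigidity of $\mathbf Q$-rank $1$ lattices}, Invent. Math. \textbf{21} (1973).
\bibitem{Ra} M.~S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math. \textbf{87} (1965).
\bibitem{Si} C.~T. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992).
\bibitem{Ya} D.~Yasaki, \emph{Explicit reduction for $\SU(2,1;\Z[i])$}, arXiv preprint, 2006.
\end{thebibliography}
\end{document}
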